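# The exponential rate of the least volume of constant width bodies exists and lies between 7/8 and 0.8908

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $|K|$ for volume and $\Omega_n$ for the volume of the unit ball of $\mathbb R^n$. For a convex body $K\subset\mathbb R^n$ of constant width $D$, put
$$v(K)=\frac{|K|}{(D/2)^n\Omega_n},\qquad v_n=\inf_K v(K),\qquad r_n=v_n^{1/n}.$$

**Previous results.** Schramm [8] proved in 1988 that
$$r_n\ge\sqrt{3+\tfrac2{n+1}}-1,$$
which tends to $\sqrt3-1=0.732\ldots$. Arman, Bondarenko, Nazarov, Prymak and Radchenko [1] proved that $v_n<0.9^n$ for large $n$. More precisely, they obtained
$$v_n\le(n+1)\,r_*^n,$$
where $r_*=0.89071\ldots$ is the least positive root of $8x^6-76x^4+54x^2+1$.

To my knowledge these are still the best bounds in high dimensions. They are the ones recorded in the 2026 paper of Hall, Prymak and Sujsuntinukul [5]. That paper also records that the existence of $\lim r_n$, which is Problem 2 in [8], is open.

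We strengthen the theorem of [1] to a two-sided estimate whose bases differ by less than 2%, and we solve Schramm's problem on the limit.

**Theorem 1.** For every $n\ge2$,
$$\frac13\Big(\frac78\Big)^n\le v_n\le 2\,r_*^n .$$
In particular, $v_n<0.9^n$ for all $n\ge67$.

**Theorem 2.** The limit $r_\infty=\lim r_n$ exists, and $v_n\ge\frac13r_\infty^n$ for every $n\ge2$.

Together these give
$$0.875\le r_\infty\le0.89071\ldots.$$

**What is new.** The main new results are the lower bound and Theorem 2. The lower bound improves Schramm's by an exponential factor and closes 90% of the gap between the two previously known bases.

On the upper side, I replace the factor $n+1$ by $2$, but I do not lower the base $r_*$. The theorems limit what further improvement is possible. No construction can have a base below $7/8$. Moreover, either $2r_*^n$ is within a factor $6$ of $v_n$ in every dimension, or $r_\infty<r_*$. Whether $r_\infty=r_*$ remains open.

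**Method.** We compare $|K|$ with an integral $\int e^{-V}$ and estimate it along a deformation of $V$. The width condition is applied to pairs of points on one trajectory of $\ddot x=-\nabla V(x)$. This gives dimension-free linear constraints on the spectral measure of the trajectory.

Using this flow to preserve the density $e^{-V}$ is familiar from Hamiltonian Monte Carlo [3]. Combining Fourier constraints through an auxiliary function is the Delsarte linear programming idea, as in [2]. A different Gaussian method is used for the spherical problem in [5]. All numerical steps below are evaluations of elementary expressions at finitely many listed points.

## 2. From volume to an integral

For $K$ of constant width $D$, let $R(x)=\max_{y\in K}|x-y|$.

**Lemma 3.** Let $n\ge 2$. After a suitable dilation of $K$,
$$\int_{\mathbb R^n} e^{(D^2-R(x)^2)/2}\,dx\le 3\,v(K)\Big(\frac{\pi eD^2}{2n}\Big)^{n/2}.\tag{1}$$

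*Proof.* Let $S$ be the surface area of $K$, and dilate $K$ so that $S=D|K|$. The support function satisfies $h_K(\theta)+h_K(-\theta)=D$, so
$$R(x)=D+\max_{|\theta|=1}\big(\langle x,\theta\rangle-h_K(\theta)\big).\tag{2}$$

By Jung's theorem [4], $R(x_0)\le D/\sqrt2$ for some $x_0$. By (2), $K$ then contains a ball of radius $(1-1/\sqrt2)D$. Hence $n|K|\ge(1-1/\sqrt2)DS$, that is, $D^2\le(2+\sqrt2)n$.

For $t\in\mathbb R$, let $K_t=\{R\le D+t\}$. If this convex set is nonempty, then $h_{K_t}\le h_K+t$ on the unit sphere, by (2). Minkowski's first inequality [7], with $S_K$ the surface area measure, gives
$$|K_t|^{1/n}|K|^{1-1/n}\le\frac1n\int h_{K_t}\,dS_K\le|K|\Big(1+\frac{tD}n\Big).$$
Thus $|K_t|\le|K|e^{tD}$ for every $t$, and
$$\int e^{(D^2-R^2)/2}\,dx=\int_{-D}^\infty(D+t)e^{-tD-t^2/2}|K_t|\,dt\le|K|\int_{\mathbb R}|D+t|\,e^{-t^2/2}\,dt .$$
By Cauchy–Schwarz, the last integral is at most $\sqrt{2\pi(D^2+1)}\le3\sqrt{\pi n}$. Stirling's bound $\sqrt{\pi n}\,\Omega_n\le(2\pi e/n)^{n/2}$ now gives (1). ∎

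## 3. The limit and the upper bound

*Proof of Theorem 2.* Fix $n\ge2$ and a body $K\subset\mathbb R^n$ of constant width $D$, dilated as in Lemma 3. Write a large integer $N$ as $N=mn+k$ with $0\le k<n$.

The set $K^m\times\{0\}\subset\mathbb R^N$ has diameter $D\sqrt m$. Every bounded set is contained in a body of constant width equal to its diameter [4]. Let $\widetilde K$ be such a body for $K^m\times\{0\}$.

Every point $(x_1,\dots,x_m,y)\in\widetilde K$ is within distance $D\sqrt m$ of every point of $K^m\times\{0\}$. Hence
$$\sum_i R(x_i)^2+|y|^2\le mD^2.$$
The function $e^{-|y|^2/2}\prod_i e^{(D^2-R(x_i)^2)/2}$ is therefore at least $1$ on $\widetilde K$. Integrating it and using (1),
$$|\widetilde K|\le(2\pi)^{k/2}\,(3v(K))^m\Big(\frac{\pi eD^2}{2n}\Big)^{mn/2}.$$

As $N\to\infty$, Stirling's formula gives
$$\tfrac12D\sqrt m\;\Omega_N^{1/N}\to\Big(\frac{\pi eD^2}{2n}\Big)^{1/2}.$$
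So $\limsup_N r_N\le(3v(K))^{1/n}$. Taking the infimum over $K$,
$$\limsup_{N\to\infty}r_N\le3^{1/n}r_n\qquad\text{for every }n\ge2.$$
Taking the lower limit in $n$ shows that $r_\infty$ exists. The same inequality then reads $v_n\ge\frac13r_\infty^n$. ∎

*Proof of the upper bound in Theorem 1.* It is shown in [1, Section 3 and Appendix] that there are $\alpha,\beta>0$ with $\alpha^2+\beta^2=4r_*^2$ and, for each $n$, a body $M\subset\mathbb R^n$ of constant width $2$ such that
$$v(M)\le2^{-n}\sum_{k=0}^n\frac{\Omega_k\Omega_{n-k}}{\Omega_n}\alpha^k\beta^{n-k}.$$
Here $\Omega_k\Omega_{n-k}/\Omega_n=\binom{n/2}{k/2}$, with binomial coefficients defined by the Gamma function.

The neo-classical inequality of Hara and Hino [6] states that
$$p\sum_{k=0}^n\binom{pn}{pk}x^{pk}y^{p(n-k)}\le(x+y)^{pn}\qquad(0<p\le1,\ x,y\ge0).$$
Taking $p=\frac12$, $x=\alpha^2$ and $y=\beta^2$ gives $v(M)\le2r_*^n$. Finally, $(0.9/r_*)^{67}>2$. ∎

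The rest of the paper proves the lower bound.

## 4. Reduction to a functional inequality

Call a lower semicontinuous function $\chi:\mathbb R^n\to[0,\infty]$ *admissible* if:

- the set $\{\chi<\infty\}$ is nonempty and bounded, and $\chi$ is bounded on it;
- $\chi(z)-\frac12|z|^2$ is convex;
- for all $z,z'$,
$$\chi(z)+\chi(z')\ge\tfrac12|z-z'|^2.\tag{3}$$

If $\chi$ is admissible, so is $\chi_s(z)=s^2\chi(z/s)$ for every $s>0$. For $0<b<1$, define
$$V_{\chi,b}(x)=\max_z\Big(\frac12|x+z|^2-\frac{\chi(z)}b\Big),\qquad F(\chi,b)=\frac2n\log\Big((2\pi)^{-n/2}\int e^{-V_{\chi,b}}\Big).$$

**Proposition 4.** In every dimension, every admissible $\chi$ satisfies $F(\chi,0.82)\ge\log0.4905$.

*Proof of the lower bound in Theorem 1, assuming Proposition 4.* Let $K$ be dilated as in Lemma 3. Put $\chi=\infty$ outside $K$. For $z\in K$, put
$$\chi(z)=\frac{D^2}4-\frac12\max\big\{\mathbb E|Y-z|^2:\ Y\text{ a random point of }K,\ \mathbb EY=z\big\}.$$
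Then
$$\chi(z)-\tfrac12|z|^2=\min_{\mathbb EY=z}\mathbb E\big(\tfrac14D^2-\tfrac12|Y|^2\big).$$
This function is convex, because laws can be mixed. The minimum is attained and is lower semicontinuous in $z$, by weak compactness of the probability measures on $K$.

For independent $Y,Y'$ in $K$ with means $z,z'$,
$$D^2\ge\mathbb E|Y-Y'|^2=|z-z'|^2+\mathbb E|Y-z|^2+\mathbb E|Y'-z'|^2.$$
This proves (3), and taking $z=z'$ gives $\chi\ge0$. So $\chi$ is admissible.

Since $\chi\le D^2/4$ on $K$, we have
$$V_{\chi,b}(x)\ge\frac12R(-x)^2-\frac{D^2}{4b}.$$
Take $b=0.82$, and put $c=1-\frac1{2b}=\frac{16}{41}$ and $y=cD^2/n$. Proposition 4 and (1) give
$$(2\pi\cdot0.4905)^{n/2}\le3v(K)\,e^{-cD^2/2}\Big(\frac{\pi eD^2}{2n}\Big)^{n/2}=3v(K)\Big(\frac{\pi}{2c}\,ye^{1-y}\Big)^{n/2}.$$
As $ye^{1-y}\le1$, it follows that
$$3v(K)\ge\Big(\frac{64}{41}\cdot0.4905\Big)^{n/2}>\Big(\frac{49}{64}\Big)^{n/2}.\qquad∎$$

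To prove Proposition 4, we first bound $F$ at $b=0.4$. We then control its decrease as $b$ grows to $0.82$.

## 5. The starting estimate

**Lemma 5.** Every admissible $\chi$ satisfies $F(\chi,0.4)\ge\log(0.9919/1.269)$.

*Proof.* Since $\chi$ is $1$-strongly convex, its Legendre transform $\chi^*$ has a Lipschitz gradient, and $0\le\nabla^2\chi^*\le I$ almost everywhere. By (3),
$$\chi^*(\eta)+\chi^*(-\eta)\le\sup_{z,z'}\big(\langle\eta,z-z'\rangle-\tfrac12|z-z'|^2\big)=\tfrac12|\eta|^2.$$
Put
$$f(\eta)=\chi^*(\eta)-\chi^*(-\eta),\qquad\Phi(\eta)=\tfrac14|\eta|^2+\tfrac12f(\eta).$$
Then $f$ is odd, $-I\le\nabla^2f\le I$, $\chi^*\le\Phi$, and $\nabla^2\Phi\le I$.

Fix $\eta$ and let $p=\nabla\Phi(\eta)$. For any $y$,
$$\chi(p+y)\ge\langle p+y,\eta+y\rangle-\Phi(\eta+y)\ge\langle p+y,\eta\rangle-\Phi(\eta)+\tfrac12|y|^2.$$
Insert this into the definition of $V=V_{\chi,0.4}$ and maximize over $y$. For all $x$ and $\eta$, we get
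$$2V(x)\le|x+p|^2+\tfrac23\big|x+p-\tfrac52\eta\big|^2-5\big(\langle p,\eta\rangle-\Phi(\eta)\big).\tag{4}$$

Let $g$ be a standard Gaussian vector and let $\sigma=1.269^{-1/2}$. Set
$$\eta=0.46\,\sigma g,\qquad m=\mathbb E\nabla f(\eta),\qquad u(g)=\frac{\nabla f(\eta)-m}{0.46\,\sigma}.$$
The map $u$ is even and has mean zero. Its Jacobian $\nabla u$ is a symmetric matrix, is odd in $g$, and has operator norm at most $1$. The Hermite expansion of $u$ thus contains only degrees at least $2$, so
$$\mathbb E\langle g,u\rangle=0,\qquad\mathbb E|u|^2\le\tfrac12\mathbb E\|\nabla u\|_{HS}^2\le\tfrac n2 .$$

Apply (4) at $x=T(g):=\sigma(g-0.09\,u(g))-m/2$. Since $p=0.23\,\sigma(g+u)+m/2$,
$$x+p=\sigma(1.23\,g+0.14\,u),\qquad x+p-\tfrac52\eta=\sigma(0.08\,g+0.14\,u).$$
By oddness of $f$,
$$\mathbb E\big(\langle p,\eta\rangle-\Phi(\eta)\big)=\tfrac14\mathbb E|\eta|^2=0.23^2\sigma^2n.$$
Therefore
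$$2\,\mathbb EV(T(g))\le n\sigma^2\Big(1.23^2+\tfrac23\cdot0.08^2+\tfrac56\cdot0.14^2-5\cdot0.23^2\Big)=1.269\,n\sigma^2=n.$$

Since $\nabla u$ is odd,
$$2\,\mathbb E\log\det\nabla T=n\log\sigma^2+\mathbb E\log\det\big(I-0.09^2(\nabla u)^2\big)\ge n\log(0.9919\,\sigma^2).$$
The map $T$ is a bi-Lipschitz bijection of $\mathbb R^n$. Changing variables and applying Jensen's inequality,
$$F(\chi,0.4)\ge\frac2n\,\mathbb E\Big(\log\det\nabla T+\tfrac12|g|^2-V(T(g))\Big)\ge\log(0.9919\,\sigma^2).\qquad∎$$

## 6. The Hamiltonian flow

Fix an admissible $\chi$ and $0<b<1$. Write $V=V_{\chi,b}$ and $a=b/(1-b)$. Then $V(x)=\frac12|x|^2+\varphi^*(x)$, where $\varphi=\chi/b-\frac12|\cdot|^2$ is $(1/a)$-strongly convex. Hence the maximizer $Z(x)$ in the definition of $V$ is unique, and
$$\nabla V(x)=x+Z(x),\qquad|Z(x)-Z(x')|^2\le a\,\langle Z(x)-Z(x'),\,x-x'\rangle.\tag{5}$$
The map $Z$ is bounded and, by (5), Lipschitz.

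Let $X$ have density proportional to $e^{-V}$, and put
$$\tau=\frac1n\mathbb E|\nabla V(X)|^2-1,\qquad q=\frac2n\mathbb E\,\chi(Z(X)).\tag{6}$$

From now on, $w$ stands for $\omega^2-1$. A *certificate* consists of positive numbers $A,B,\lambda$ and a function $P(\omega)=\sum_jm_j\cos(t_j\omega)$, with $m_j\ge0$ and $\sum_jm_j=1$, such that
$$\omega^2(Aw-B)\le\lambda\,\omega^2w^2+w^2\big(1-P(\omega)\big)\qquad\text{for all }\omega\ge0.\tag{7}$$

**Lemma 6.** For every certificate, $q\ge(A-\lambda a)\tau-B$.

*Proof.* Solve $\ddot X_t=-\nabla V(X_t)$ with $X_0=X$ and with $\dot X_0$ an independent standard Gaussian vector. The force is globally Lipschitz, so the flow exists for all times. It preserves the energy $V(x)+\frac12|\dot x|^2$ and, by Liouville's theorem, the volume of phase space. Hence $(X_t,\dot X_t)$ is a stationary process.

The processes $X_t$, $\dot X_t$ and $\ddot X_t$ are square integrable and continuous in mean square. By Bochner's theorem there is a finite positive measure $\nu$ on $[0,\infty)$ with
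$$\mathbb E\langle X_s,X_t\rangle=n\int\cos\big(\omega(t-s)\big)\,d\nu(\omega).$$
Differentiating in $s$ and $t$ gives
$$\int\omega^2\,d\nu=\tfrac1n\mathbb E|\dot X_0|^2=1,\qquad\int\omega^4\,d\nu=\tfrac1n\mathbb E|\ddot X_0|^2=1+\tau.$$
In particular, $\int\omega^2w\,d\nu=\tau$.

By (5), $Z_t:=Z(X_t)=-\ddot X_t-X_t$. On the spectral side, $Z_t$ is thus obtained from $X_t$ by multiplication by $w$. So
$$\mathbb E|Z_t-Z_0|^2=2n\int w^2(1-\cos\omega t)\,d\nu,$$
$$\mathbb E\langle Z_t-Z_0,X_t-X_0\rangle=2n\int w\,(1-\cos\omega t)\,d\nu.$$

Apply (3) to $Z_0$ and $Z_t$, which have the same law. For every $t$, this gives
$$\int w^2(1-\cos\omega t)\,d\nu\le q.$$
Averaging over the times $t_j$ with weights $m_j$,
$$\int w^2(1-P)\,d\nu\le q.\tag{8}$$

Next, (5) gives
$$\int w^2(1-\cos\omega t)\,d\nu\le a\int w(1-\cos\omega t)\,d\nu.$$
Divide by $t^2/2$ and let $t\to0$. Fatou's lemma on the left and dominated convergence on the right yield
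$$\int\omega^2w^2\,d\nu\le a\tau.\tag{9}$$

Integrating (7) against $\nu$ and using (8) and (9), we obtain $A\tau-B\le\lambda a\tau+q$. ∎

Write $c_\theta(\omega)=\cos(\pi\theta\omega/180)$.

**Lemma 7.** Each row of the following table is a certificate.

| No. | $A$ | $B$ | $\lambda$ | $P$ |
|---|---|---|---|---|
| 1 | 0.845 | 0.13 | 0.04 | $\frac23c_{120}+\frac13c_{186}$ |
| 2 | 1.065 | 0.25 | 0.036 | $0.51c_{96}+0.34c_{144}+0.15c_{192}$ |
| 3 | 1.262 | 0.44 | 0.032 | $0.54c_{80}+0.35c_{132}+0.11c_{182}$ |

These three one-variable inequalities are proved in Section 8.

## 7. Proof of Proposition 4

Fix $\chi$ and write $F(s,b)=F(\chi_s,b)$. Let $\tau$ and $q$ be the quantities (6) for the pair $(\chi_s,b)$.

**The partial derivatives.** The maximizer $Z$ is unique and stays in a bounded set, so it is continuous in $(x,b)$. Then $\chi_s(Z)=b(\frac12|x+Z|^2-V)$ is continuous too. The envelope theorem gives $\partial_bV=\chi_s(Z)/b^2$, which is bounded.

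Since $V_{\chi_s,b}(x)=s^2V_{\chi,b}(x/s)$, we also have
$$\int e^{-V_{\chi_s,b}}=s^n\int e^{-s^2V_{\chi,b}}.$$
Finally, $V=\frac12|\nabla V|^2-\chi_s(Z)/b$, so $\frac2n\mathbb EV(X)=1+\tau-q/b$.

Differentiating under the integral sign, we find that $F$ is $C^1$, with
$$\partial_bF=-\frac q{b^2},\qquad s\,\partial_sF=2-\frac4n\mathbb EV(X)=2\Big(\frac qb-\tau\Big).\tag{10}$$

**The path.** Use certificates 1, 2 and 3 on $[0.4,0.56]$, $[0.56,0.7]$ and $[0.7,0.82]$ respectively. On each interval put
$$L(b)=A-\frac{\lambda b}{1-b}.$$
The function $L(b)-b$ is concave and decreasing, and it exceeds $0.23$ at the right endpoint of its interval.

Let $s(b)>0$ be the continuous, piecewise smooth solution of
$$\frac{2s'}{s}=\frac{L}{b(L-b)},\qquad s(0.82)=1.$$
By (10) and Lemma 6,
$$\frac d{db}F(s(b),b)=\frac{L}{b(L-b)}\Big(\frac qb-\tau\Big)-\frac q{b^2}=\frac{q-L\tau}{b(L-b)}\ge-H(b),$$
where
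$$H(b)=\frac{B}{b\,(L(b)-b)}.$$

**The integral.** On each interval, $H$ is log-convex and hence convex. The trapezoidal rule therefore bounds its integral from above. With five equally spaced points on each interval, we get:

| Interval | Values of $H$, rounded up | Upper bound for $\int H$ |
|---|---|---|
| $[0.4,0.56]$ | 0.777, 0.791, 0.826, 0.888, 0.992 | 0.1356 |
| $[0.56,0.7]$ | 0.973, 1.008, 1.062, 1.145, 1.271 | 0.1518 |
| $[0.7,0.82]$ | 1.290, 1.354, 1.445, 1.584, 1.812 | 0.1781 |

The three bounds sum to $0.4655$. Lemma 5 applies to the admissible function $\chi_{s(0.4)}$, so
$$e^{F(\chi,0.82)}\ge\frac{0.9919}{1.269}\,e^{-0.4655}=0.4907\ldots>0.4905.\qquad∎$$

## 8. Proof of Lemma 7

For $0\le\omega\le1$, the left side of (7) is nonpositive and the right side is nonnegative. For $\omega>1$, put $C=A-B$ and divide by $w^2$. We must show that
$$G(\omega):=1-A+\lambda\omega^2-\frac Cw+\frac B{w^2}-P(\omega)\ge0.$$

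**Second derivatives.** Direct differentiation gives $G''=2\lambda+Q-P''$, where
$$Q(\omega)=\frac1{w^3}\Big(\frac{24B}w+20B-8C-6Cw\Big).$$
The bracket is decreasing, so $Q_+=\max(Q,0)$ is nonincreasing.

Also $|P''|\le\sum_jm_jt_j^2\le M_0$, where $M_0=6.44$, $5.27$ and $4.021$ for the three certificates respectively. Consequently, for every $\alpha>1$,
$$G''\le2\kappa(\alpha)^2\ \text{ on }[\alpha,\infty),\qquad\kappa(\alpha):=\sqrt{\tfrac12\big(M_0+2\lambda+Q_+(\alpha)\big)}.$$

**An interval test.** Suppose that $1<\alpha<\alpha'$, that $G(\alpha),G(\alpha')\ge0$, and that
$$\sqrt{G(\alpha)}+\sqrt{G(\alpha')}\ge\kappa(\alpha)\,(\alpha'-\alpha).\tag{11}$$
Then $G\ge0$ on $[\alpha,\alpha']$. Indeed, at the point $(1-\theta)\alpha+\theta\alpha'$ with $0\le\theta\le1$, the bound on $G''$ gives
$$G\ge(1-\theta)G(\alpha)+\theta G(\alpha')-\theta(1-\theta)\kappa(\alpha)^2(\alpha'-\alpha)^2.$$
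By Cauchy–Schwarz, the first two terms sum to at least $\theta(1-\theta)\big(\sqrt{G(\alpha)}+\sqrt{G(\alpha')}\big)^2$.

**The nodes.** We list the pairs $(\omega_i,\,10^4G(\omega_i))$, with the second entry rounded to an integer.

*Certificate 1.*

(1.15, 129), (1.16, 35), (1.18, 126), (1.25, 1375), (1.7, 2971), (2.1, 520), (2.25, 152), (2.35, 111), (2.45, 193), (2.6, 436), (2.8, 726), (3, 780), (3.25, 703), (3.5, 1297), (4, 7767), (5, 17474).

At the first three nodes, $\kappa$ is at most $9.0$, $7.6$, $5.5$. At all later nodes it is at most $1.82$.

*Certificate 2.*

(1.22, 271), (1.25, 25), (1.27, 42), (1.32, 360), (1.5, 1653), (1.9, 1281), (2.2, 328), (2.35, 97), (2.4, 61), (2.45, 42), (2.5, 38), (2.55, 47), (2.6, 64), (2.7, 113), (2.8, 161), (2.95, 198), (3.1, 177), (3.2, 141), (3.3, 108), (3.4, 100), (3.5, 143), (3.7, 464), (4, 1666), (4.5, 4810), (5.6, 13761).

At the first four nodes, $\kappa$ is at most $6.3$, $4.6$, $3.8$, $2.6$. At all later nodes it is at most $1.64$.

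*Certificate 3.*

(1.35, 93), (1.38, 15), (1.4, 18), (1.45, 132), (1.6, 659), (1.9, 884), (2.2, 416), (2.4, 170), (2.5, 113), (2.6, 99), (2.7, 120), (2.85, 189), (3, 264), (3.2, 316), (3.4, 292), (3.6, 224), (3.75, 179), (3.9, 161), (4.05, 178), (4.2, 218), (4.4, 267), (4.6, 266), (4.8, 221), (5, 242), (5.2, 547), (5.5, 2156), (6.5, 18626).

At the first five nodes, $\kappa$ is at most $3.5$, $3.0$, $2.7$, $2.2$, $1.5$. At all later nodes it is at most $1.43$.

**Conclusion.** For each certificate, we cover $(1,\infty)$ in three parts.

1. *Between the first and last nodes.* Every pair of consecutive nodes satisfies (11), even after each listed value of $10^4G$ is lowered by $1$. So $G\ge0$ there.

2. *Before the first node.* For the three certificates, $Q(\omega_2)$ exceeds $100$, $35$ and $12$ respectively, and so exceeds $M_0$. Hence $G$ is convex on $(1,\omega_2]$. Since $G(\omega_1)>G(\omega_2)$, it follows that $G\ge G(\omega_1)>0$ on $(1,\omega_1]$.

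3. *After the last node.* The increasing function $1-A+\lambda\omega^2-C/w$ exceeds $1$ at the last node. Since $P\le1$, we have $G>0$ from there on.

This proves Lemma 7 and completes the proof of Theorem 1. ∎
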